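\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\sP}{\#\mathrm{P}}

\begin{document}

\title{The Number of Finite $p$-Groups: \\ Complexity and Universality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
Let $f(p^n)$ be the number of groups of order $p^n$. Our primary goal is to prove that computing $f(p^n)$ is $\sP$-hard, and that for each fixed large prime $p$ it is hard for $\sP_1$, the class of counting problems with unary input. We also locate the difficulty: the leading $O(n^2)$ digits of $f(p^n)$ can be found in polynomial time, while finding the leading $n^{2+\ep}$ digits is already hard. Both results come from a universality theorem. For any finitely presented ring, the number of its $r$-dimensional representations over $\F_p$ can be read off from the single integer $f(p^n)$, with $n$ polynomial in $r$. The proof sorts $p$-groups by the eigenvalues of their automorphisms.

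\section*{Notation and Terminology}

All groups are finite, and in the proofs $p \ge 5$ is a prime.
\begin{itemize}
\item $f(N)$ = the number of isomorphism classes of groups of order $N$.
\item $G'$, $Z(G)$, $\Phi(G)$, $\gamma_i(G)$ = the derived subgroup, center, Frattini subgroup and lower central terms of $G$. Also $d(G) = \dim G/\Phi(G)$ and $[x,y] = x^{-1}y^{-1}xy$.
\item $\Gamma_d = |\GL(d,\F_p)|$.
\item $[P] = 1$ if the statement $P$ is true, and $0$ otherwise. For a tuple $\bd$ of integers, $|\bd|$ is their sum.
\item $\theta(u) = (-1)^u p^{\binom u2}$. For an $\F_p$-vector space $U_0$ we have $\sum_{U \le U_0} \theta(\dim U) = [U_0 = 0]$.
\item A rational number $c$ has \emph{height at most $h$} if $|c| \le p^h$ and $\Gamma_h^h c \in \Z$.
\item $\sP$ = the functions counting the accepting paths of a nondeterministic polynomial-time machine. $\sP_1$ = those whose input is a unary word $1^m$ (Valiant~\cite{val}). Hardness refers to deterministic polynomial-time Turing reductions.
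\item A \emph{program} is a list of instructions, each applying $+$, $-$, $\times$, $\div$ or $\lfloor\cdot\rfloor$ to rational numbers already available, starting from $1$, $p$ and the input. The list does not depend on $p$. Programs indexed by integer parameters are \emph{short} if they can be written down in time polynomial in the parameters, and run in time polynomial in the parameters, $\log p$ and the length of the input.
\end{itemize}

\section{Introduction}

How many groups of order $p^n$ are there? The asymptotic form of this question now has a good answer. Higman~\cite{hig1} and Sims~\cite{sim} showed that $\log_p f(p^n) \sim 2n^3/27$. Recently Li and Qiao~\cite{lq} proved that
\[
\log_p f(p^n) = \tfrac{2}{27}n^3 - \tfrac49 n^2 + O(n),
\]
and Su and Xia~\cite{sx} found an asymptotic formula for $f(p^n)$ itself. Both papers show that almost every group of order $p^n$ has a central elementary abelian Frattini subgroup.

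Much less is known about the exact value. Formulas have been found for $n \le 7$ (see O'Brien and Vaughan-Lee~\cite{ovl}). Higman's PORC conjecture~\cite{hig2} predicts that for each $n$, the function $p \mapsto f(p^n)$ is polynomial on the residue classes of some modulus. Higman proved this for groups with central elementary abelian Frattini subgroup, and Evseev~\cite{evs} for groups with central Frattini subgroup. Du Sautoy and Vaughan-Lee~\cite{dsvl} found a family of groups whose number is not of this form; see also Stanojkovski and Voll~\cite{sv}. Such examples say nothing about the total, because the contributions of different families may cancel.

One can ask more broadly whether there is any usable formula. Following Wilf~\cite{wil}, we measure a formula by the time needed to evaluate it. The number $f(p^n)$ has only $O(n^3)$ digits in base $p$, so its size does not rule out an algorithm that is polynomial in $n$. We show that such an algorithm, even for one large prime, would solve every problem in $\sP_1$ in polynomial time. In particular it would give $\mathrm{EXP} = \mathrm{NEXP}$ (Book~\cite{boo}). We know of no earlier hardness result for $f(p^n)$.

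Our starting point is the thesis of Helleloid~\cite{hel} and his work with Martin~\cite{hm}. They apply the Cauchy--Frobenius Lemma and show that the terms coming from non-identity linear maps are negligible, so that in their asymptotic sense the automorphism group of a $p$-group is almost always a $p$-group. Bl\"aser, Li, Qiao and Rogovskyy~\cite{blqr} and Su and Xia~\cite{sx} give sharp estimates of this kind for bilinear maps. We study the negligible terms themselves. They occupy known positions among the digits of $f(p^n)$, so they can be recovered exactly, and they turn out to contain the solutions of arbitrary counting problems.

Section~\ref{s_main} states the results and outlines the proof. Sections~\ref{s_typical} through~\ref{s_machines} and Appendix~\ref{a_estimates} give the details.

\section{The Number of $p$-Groups is Hard to Compute}
\label{s_main}

\subsection{The Main Theorem}

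\begin{thm} \label{mainthm}
There is a constant $p_0$ with the following property. Let $g(q,1^m)$ be a function in $\sP$, with $q$ written in binary. Then there are a constant $C$ and a polynomial-time algorithm that computes $g(p,1^m)$ from $p$, $1^m$, $1^n$ and $f(p^n)$, whenever $p > p_0$ is prime and $n \ge C(m+\log p)^C$. Furthermore:
\begin{enumerate}
\item[(a)] For each prime $p > p_0$, the function $1^n \mapsto f(p^n)$ is $\sP_1$-hard.
\item[(b)] The function $N \mapsto f(N)$, on prime powers written in binary, is $\sP$-hard.
\end{enumerate}
\end{thm}

The group theory in the proof is contained in the next result.

\begin{thm} \label{repthm}
Let $R$ be a ring given by finitely many generators and relations. There is a constant $C$ with the following property. If $p > C$, $r \ge 1$ and $n \ge Cr^C$, then a short program computes from $f(p^n)$ the number of homomorphisms $R \to M_r(\F_p)$ under which the generators have prescribed ranks.
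\end{thm}

Taking $r = 1$ gives the number of $\F_p$-points of any affine scheme of finite type over $\Z$. This case is in the spirit of the universality theorems of Mn\"ev~\cite{mne} and Belkale and Brosnan~\cite{bb}. For Theorem~\ref{mainthm} it is essential that $n$ be polynomial in $r$ and that $p$ may stay fixed as $r$ grows.

\subsection{An Outline of the Proof of the Main Theorem}

The Cauchy--Frobenius Lemma writes $f(p^n)$ as a weighted count of pairs $(G,\sigma)$ with $\sigma \in \Aut(G)$. Section~\ref{s_typical} shows that, with very few exceptions, there is a scalar $\lambda$ such that $\sigma$ acts as $\lambda$ on $d$ generators and as $\lambda^2$ on $s$ central elements, where $k = n-d-s$ is small. Section~\ref{s_frames} counts the pairs with given $k$ exactly. The answer is an explicit function of $d$ and $s$ times a Laurent polynomial in $p^d$ and $p^s$.

Section~\ref{s_recover} reads the coefficients of these polynomials from the digits of $f(p^n)$. This gives a finer count, in which the multiplicities $d$ and $s$ attached to one eigenvalue are prescribed. We then fix $d$ and $s$ and let $k$ grow. The finer count has an expansion of the same kind, governed by a second eigenvalue, so the argument can be repeated. After a bounded number of rounds we can prescribe many eigenvalues and the relations among them. This removes the problem of cancellation.

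Section~\ref{s_reps} chooses the eigenvalues so that the remaining groups correspond to arrangements of subspaces, and deduces Theorem~\ref{repthm}. Section~\ref{s_machines} constructs one ring whose representations are the computations of a universal machine, and deduces Theorem~\ref{mainthm}.

\subsection{Concluding Remarks on the Main Theorem}

The proof shows where the hard digits lie.

\begin{cor} \label{digitcor}
Fix a prime $p > p_0$. For each fixed $t$, the number $f(p^n)$ can be computed with relative error at most $p^{-tn^2}$ in time polynomial in $n$. For each fixed $\ep > 0$, computing it with relative error at most $p^{-n^{2+\ep}}$ is $\sP_1$-hard.
\end{cor}

\begin{proof}
We have $\log_p f(p^n) = 2n^3/27 + O(n^2)$ by~\cite{hig1} and Lemma~\ref{largek}. Lemma~\ref{expansion} with $m = 0$, together with Theorem~\ref{formthm}, approximates $f(p^n)$ to the first accuracy by an explicit sum with finitely many fixed coefficients. For the second statement, the reduction uses $f(p^n)$ only through Theorem~\ref{stepthm} with $m = 0$, and there $k$ is polynomial in the size of the instance. It suffices to choose $n$ so that $n^{\ep} - k$ is large.
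\end{proof}

Since our programs do not depend on $p$, there is also an unconditional consequence. It contradicts the PORC conjecture.

\begin{cor}
For every sufficiently large $n$, there is no finite set of rational polynomials such that, for each large prime $p$, one of them takes the value $f(p^n)$ at $p$.
\end{cor}

\begin{proof}
Call a function of $p$ piecewise rational if at each large prime it agrees with one of finitely many elements of $\mathbb{Q}(p)$. Such functions are closed under the arithmetic operations. They are closed under $\lfloor\cdot\rfloor$ too, since a rational function is a polynomial plus $o(1)$. Suppose $f(p^n)$ is piecewise rational and $n$ is large. By Theorem~\ref{repthm}, so is the number of solutions of $y^2 = x^3-x$ in $\F_p$. For $p \equiv 1 \pmod 4$ this number is $p-2a$, where $p = a^2+b^2$ (see~\cite[Section 18.4]{ir}). Since $|a| \le \sqrt p$, it follows that $a$ is bounded. Then only $O(\sqrt x)$ primes up to $x$ would be congruent to $1$ modulo $4$, which is false.
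\end{proof}

The constant $p_0$ is very large, and we have not computed it. Our method needs many eigenvalues in $\F_p$, so it leaves the following open.

\begin{question}
Is the function $1^n \mapsto f(2^n)$ also $\sP_1$-hard?
\end{question}

\section{The Automorphisms of a Typical $p$-Group}
\label{s_typical}

A \emph{pair} is $X = (G,\sigma)$, where $G$ is a $p$-group and $\sigma \in \Aut(G)$. Homomorphisms of pairs commute with $\sigma$, and sums over pairs run over isomorphism classes. The pairs with given $G$ correspond to the conjugacy classes of $\Aut(G)$, and their automorphism groups are the centralizers. Hence
\begin{equation} \label{cauchy}
f(p^n) = \sum_{|X| = p^n} \frac{1}{|\Aut(X)|}.
\end{equation}

For $\nu \in \F_p^{\times}$, let $F_\nu$ be the cyclic group of order $p$ with $\sigma(x) = x^\nu$. We call $\nu$ its \emph{weight}. Put
\[
D_\nu(X) = \Hom(X,F_\nu), \qquad S_\nu(X) = \{z \in Z(G) : z^p = 1,\ \sigma(z) = z^\nu\},
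\]
and $d_\nu(X) = \dim D_\nu(X)$. Evaluation pairs $D_\nu$ with $S_\nu$. Let $D_\nu^\circ$ and $S_\nu^\circ$ be the two kernels of this pairing. If $E \le S_\nu$ and $E^* \le D_\nu$ are perfectly paired, then $X$ is the direct product of $E$ and the common kernel of $E^*$.

\begin{defn}
A pair $X$ of order $p^n$ is \emph{$K$-typical} if, for some $\lambda$, the spaces $D_\lambda^\circ(X)$ and $S_{\lambda^2}^\circ(X)$ have dimensions at least $n/5$ whose sum is at least $n-K$.
\end{defn}

\begin{thm} \label{typicalthm}
There is an absolute constant $C_0$ such that, if $t \ge 1$ and $n \ge C_0t$, then at most $p^{2n^3/27 - tn^2}$ pairs of order $p^n$ fail to be $C_0t$-typical.
\end{thm}

The concentration theorems of~\cite{lq,sx} give a fixed saving of order $n^2$ in the exponent. We need the saving to grow with $t$, so we give a proof. It follows Sims' method as presented in~\cite[Chapter 5]{bnv}.

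\subsection{Groups with a Small Center}

In this section implied constants are absolute, and a piece of data \emph{costs} $x$ if there are at most $p^x$ possibilities for it. For $G$ of order $p^n$, put
\[
V = G/\Phi(G), \qquad W = \{z \in G' \cap Z(G) : z^p = 1\},
\]
and write $d = \dim V$, $s = \dim W$, $|G'| = p^m$ and $k = n-d-s$. Choosing $O(n)$ elements, a subgroup or an automorphism of a known group of order at most $p^n$ costs $O(n^2)$.

We use two standard facts. First, if $Z$ is central of order $p$ in a $p$-group $Q$, then inflation $H^2(Q/Z,\F_p) \to H^2(Q,\F_p)$ has kernel of dimension at most $1$ and cokernel of dimension at most $d(Q)+1$. So if $d(Q) \le r$ and $|Q| \le p^n$, then $\dim H^2(Q,\F_p) \le (r+1)n$, and such a group $Q$ costs $O((r+1)n^2)$.

Second, suppose $\Phi(G) \le H \le G$ and the elements $x_i$ lift a basis of $G/H$. Then $G$ is determined by $H$, the automorphisms of $H$ induced by the $x_i$, the powers $x_i^p$, and the commutators $c = [x_j,x_i]$. Suppose that everything but the commutators is given, along with $G' \le H$. Then:
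\begin{itemize}
\item[$(*)$] Each $c$ is determined modulo $C_{G'}(H)$. If it is known modulo $G' \cap Z(G)$, then it is determined modulo $W$.
\end{itemize}
The first claim holds because the action of $c$ on $H$ is known. The second holds because $(x_jc)^p = (x_j^p)^{x_i}$ is known, and multiplying $c$ by a central element $z$ multiplies $(x_jc)^p$ by $z^p$.

\begin{lem} \label{smallk}
The groups with given $d$, $s$ and $k$ cost at most $s\binom d2 + O(k^2n+n^2)$.
\end{lem}

\begin{proof}
The group $\Phi(G)/W$ is generated by at most $k$ commutators and $p$-th powers, which involve at most $2k$ elements of $G$. We can also find at most $k$ elements whose centralizer in $G'$ is $G' \cap Z(G)$. Let $H$ be generated by $W$ and all these elements. Then $\Phi(H)W = \Phi(G)$. So if $x_1,\dots,x_d$ lift a basis of $V$ and $x_1,\dots,x_r$ lift a basis of $H/\Phi(G)$, then $r \le 3k$ and $H = \langle W,x_1,\dots,x_r\rangle$.

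As $H$ is a central extension by $W$ of a group of order at most $p^{4k}$, it costs $O(k^2n)$. The action on $H$ is determined by the commutators $[x_a,x_i]$ with $a \le r < i$, which cost $r(d-r)(s+k)$. The powers cost $O(n^2)$. By $(*)$, the other commutators cost $s\binom{d-r}2$.
\end{proof}

Now let $G$ be non-abelian. Put $D_0 = G'$ and $D_{i+1} = D_i^p[D_i,G]$. Write $y = \dim D_0/D_1$ and $z = m-y$. The \emph{Sims rank} $u$ is the least dimension of a subspace of $V$ whose commutators span $D_0/D_1$. We quote three facts from~\cite[Propositions 3.8, 5.2 and 5.5]{bnv}.
\begin{itemize}
\item The generators $x_1,\dots,x_d$ can be chosen so that the subspaces $B_j \le D_0/D_1$ spanned by the $[x_a,x_b]$ with $a,b \le j$ satisfy $0 = B_1 < \cdots < B_u = D_0/D_1$. In particular $u \le y+1$.
\item The subgroup $H = \langle x_1,\dots,x_u\rangle$ satisfies $\gamma_i(H) = \gamma_i(G)$ for $i \ge 2$.
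\item The alternating maps $\F_p^d \times \F_p^d \to \F_p^y$ of Sims rank $u$ cost at most $d^2(y-u+1)/2 + O(n^{8/3})$.
\end{itemize}

\begin{lem} \label{simslem}
The non-abelian groups with given $d$, $m$ and $u$ cost at most
\[
\tfrac12(m-u)(d^2+um) + O(n^{8/3}).
\]
\end{lem}

\begin{proof}
Choose $w_1,\dots,w_m$ lifting bases of $D_0/D_1, D_1/D_2,\dots$ in turn, as follows. For $j < u$, take $w_j = [x_a,x_{j+1}]$ for some $a \le j$. Complete the first basis with elements $[x_a,x_b]$, where $a,b \le u$. Choose each later basis from the elements $w^p$ and $[w,x_a]$, where $a \le u$ and $w$ is in the preceding basis. Each element of $G'$ has a normal form $w_1^{e_1}\cdots w_m^{e_m}$ with $0 \le e_j < p$. Record:
\begin{enumerate}
\item the definitions of the $w_j$, the normal forms of the $w_j^p$, and $d$ relators that present $G/G'$ as an abelian group, with their normal forms;
\item the normal forms of all $[x_i,x_j]$;
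\item the normal forms of $[w_j,x_i]$ for $i \le u$ and $j \ge i-1$.
\end{enumerate}
These cost, respectively, $O(n^2)$, at most $d^2(m-u)/2 + O(n^{8/3})$, and at most
\[
z(uy - u^2/2) + uz^2/2 + O(n^2) = uz(2m-u-z)/2 + O(n^2).
\]
Since $z \le m-u+1$, the last quantity is at most $um(m-u)/2 + O(n^2)$.

It remains to show that the record determines $G$. Given two groups with the same record, let $\hat G$ be the subgroup of their direct product generated by the pairs $\hat x_i$ of corresponding generators. Define $\hat w_j$ and $\hat H$ in the same way. The recorded relations hold in $\hat G$, and $\hat w_j \in \hat H'$. By downward induction on $j$, the group $\langle \hat w_j,\dots,\hat w_m\rangle$ is normal in $\hat H$ and has order at most $p^{m-j+1}$, for each $j > y$. Let $\hat D = \langle \hat w_{y+1},\dots,\hat w_m\rangle$.

We claim that for $i \le u$, the element $\hat x_i$ centralizes every $\hat w_j$ modulo $\hat D\gamma_4(\hat H)$. For $j \ge i-1$ this is recorded. Otherwise $\hat w_j = [\hat x_a,\hat x_b]$ with $a,b < i$, and the claim follows from the Jacobi identity by induction on $i$. Hence $\gamma_3(\hat H) \le \hat D\gamma_4(\hat H)$, and so $\gamma_3(\hat H) \le \hat D$ by nilpotency. Therefore $|\hat H'| \le p^m$. By item 2, every $\hat x_i$ normalizes $\hat H$ and hence $\hat H'$. The quotient $\hat G/\hat H'$ is abelian, of order at most $|G/G'|$. So $|\hat G| \le p^n$, and both projections of $\hat G$ are isomorphisms.
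\end{proof}

\begin{lem} \label{largek}
There are absolute constants $\eta > 0$ and $C$ such that, for $0 \le K \le \eta n$, the groups with $k \ge K$ cost at most $2n^3/27 - Kn^2/5 + Cn^2$.
\end{lem}

\begin{proof}
We have $s\binom d2 \le 2(n-k)^3/27$. So for a small absolute $\ep > 0$, Lemma~\ref{smallk} deals with $K \le k \le \ep n$. It suffices to show that the groups with $k > \ep n$ cost at most $(2/27-\eta)n^3$ when $n$ is large.

Fix $\delta$ much smaller than $\ep$. By Lemmas~\ref{simslem} and~\ref{cubic}, we may assume that $u$, $|d-2n/3|$ and $|m-n/3|$ are at most $\delta n$. Then $\Phi(G)$ lies in a subgroup $H$ with $d(H) \le 3\delta n$. The group $H$, the action of the $x_i$ on it and the powers $x_i^p$ cost $O(\delta n^3+n^2)$. Put $b = \lfloor \ep n/3\rfloor$.

If $|G' : G' \cap Z(G)| < p^b$, then by $(*)$ each commutator costs at most $b+s \le n-d-2b$. Otherwise we can number the $x_i$ so that $H_1 = \langle H,x_1,\dots,x_b\rangle$ satisfies $|G' : C_{G'}(H_1)| \ge p^b$. The commutators involving $x_1,\dots,x_b$ cost $m$ each, and they determine $H_1$ and the action on it. By $(*)$, each of the others costs at most $m-b$. In both cases the total cost is at most $(2/27 - c\ep + O(\delta))n^3$ for an absolute $c > 0$.
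\end{proof}

\subsection{A Proof of Theorem~\ref{typicalthm}}

Let $K$ be a large constant multiple of $t$, and let $b$ be a large constant multiple of $K$. Each group has at most $p^{n^2}$ automorphisms. By Lemma~\ref{largek} we may therefore discard the pairs with $k \ge K$. We may also discard those in which $G$ has a direct factor $C_p^K$, since there are only $f(p^{n-K})$ such groups.

Among the remaining pairs, fix $d$, $s$ and the actions of $\sigma$ on $V$ and $W$. The quotient $G/W$ and its automorphism cost $O(Kn^2)$. The extension class in $H^2(G/W,W)$ is $\sigma$-invariant. Inflation from
\[
H^2(V,W) \cong \Hom(\Lambda^2V,W) \oplus \Hom(V,W)
\]
has kernel and cokernel of dimension $O(Kn^2)$. So these pairs cost at most
\[
\dim \Hom_\sigma(\Lambda^2V,W) + O(Kn^2).
\]
We may thus assume $d,s \ge n/4$, since otherwise $s\binom d2 \le 9n^3/128$. We may also discard any action for which $\Hom_\sigma(\Lambda^2V,W)$ has codimension at least a fixed multiple of $bn^2$ in $\Hom(\Lambda^2V,W)$. There are two such cases. Similar rank estimates appear in~\cite{blqr,sx}.

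Suppose that $\sigma-\lambda$ has rank at least $4b$ on $V$ for every $\lambda \in \F_p$. Then there are $v_1,\dots,v_b$ such that the vectors $v_i$ and $\sigma v_i$ are independent. Indeed, if a maximal such family spans $U$, then $\sigma$ maps a complement of $U$ to $V/U$ by a scalar $\lambda$, so $\sigma-\lambda$ has rank at most $2\dim U$. Let $U$ be the span of the $2b$ vectors, and let $U'$ be a complement to $\sigma^{-1}U$. Projecting to $U \otimes V/U$ shows that, for every $\mu \in \overline{\F}_p$, the map $\Lambda^2\sigma - \mu$ kills no sum $\sum v_i \wedge u_i$ with $u_i \in U'$ not all zero. Its rank is thus at least $b(d-2b)$. Filtering $W \otimes \overline{\F}_p$ by invariant subspaces, we see that the codimension is at least $sb(d-2b)$.

So we may assume that some eigenvalue $\lambda$ has an eigenspace of codimension less than $4b$ in $V$. Every equivariant map sends the exterior square of this eigenspace into the $\lambda^2$-eigenspace of $W$. If the latter has codimension at least $b$, then the codimension in question is at least $b\binom{d-4b}2$.

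For the pairs that are left, $d_\lambda(X) \ge d-4b$, and the pairing of $D_\lambda$ with $S_\lambda$ has rank less than $K$. The $\lambda^2$-eigenspace of $W$ lies in $S_{\lambda^2}^\circ$ and has dimension at least $s-b$. So $X$ is $(5b+2K)$-typical. \qed

\section{Counting Pairs with Prescribed Eigenvalues}
\label{s_frames}

We would like to count pairs with prescribed dimensions of $D_\lambda$ and $S_\mu$. A direct factor $F_\nu$ contributes to both $D_\nu$ and $S_\nu$, and this spoils the shape of the answer. The signed count defined next corrects for it.

\subsection{Frames}

\begin{defn}
Fix subsets $\Lambda,\Omega \subseteq \F_p^\times$. A \emph{frame} on $X$ consists of subspaces $A_\lambda \le D_\lambda(X)$ for $\lambda \in \Lambda$ and $Z_\mu \le S_\mu(X)$ for $\mu \in \Omega$, such that:
\begin{itemize}
\item $A_\lambda = D_\lambda$ if $\lambda \notin \Omega$, and $Z_\mu = S_\mu$ if $\mu \notin \Lambda$;
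\item $D_\nu^\circ \le A_\nu$, $S_\nu^\circ \le Z_\nu$ and $A_\nu$ annihilates $Z_\nu$, if $\nu \in \Lambda \cap \Omega$.
\end{itemize}
For $\nu \in \Lambda \cap \Omega$, the spaces $A_\nu^\perp/Z_\nu$ and $Z_\nu^\perp/A_\nu$ are perfectly paired. Let $u_\nu$ be their dimension, and put $u_\nu = 0$ for all other $\nu$. The \emph{mass} of the frame is $\prod_\nu \theta(u_\nu)$. The frame is \emph{tight} if all $u_\nu = 0$.
\end{defn}

For tuples $\bd = (d_\lambda)$ and $\bs = (s_\mu)$, let $T_{\Lambda,\Omega}(\bd,\bs,k)$ be the sum, over pairs $X$ of order $p^{|\bd|+|\bs|+k}$, of $1/|\Aut(X)|$ times the total mass of the frames with $\dim A_\lambda = d_\lambda$ and $\dim Z_\mu = s_\mu$. It vanishes if $k < 0$.

\begin{lem} \label{forget}
Remove one element from $\Lambda$ or from $\Omega$. For each $X$, the total mass of the frames whose remaining dimensions are prescribed does not change.
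\end{lem}

\begin{proof}
Only $\nu \in \Lambda \cap \Omega$ needs comment. For fixed $Z_\nu$, the sum of $\theta(u_\nu)$ over $D_\nu^\circ \le A_\nu \le Z_\nu^\perp$ is $[Z_\nu^\perp = D_\nu^\circ] = [Z_\nu = S_\nu]$. The other case is symmetric.
\end{proof}

For a pair $Y$, let $N(Y)$ be the common kernel of the $D_\lambda(Y)$ with $\lambda \in \Lambda$. Then $Y/N(Y) \cong \prod_{\lambda \in \Lambda} F_\lambda^{d_\lambda(Y)}$. Let $\Ext_\mu(Y)$ be the vector space of classes of central extensions $1 \to F_\mu \to X \to Y \to 1$ of pairs. We let $U$ range over the subgroups $\prod_{\nu \in \Omega} U_\nu$ with $U_\nu \le S_\nu(Y) \cap N(Y)$. Let $\Ext_\mu(Y,U)$ be the subspace of extensions in which every element of every $U_\nu$ lifts to $S_\nu(X)$. Put
\[
e_\mu(Y,U) = \dim \Ext_\mu(Y,U) - d_\mu(Y), \qquad e_\mu(Y) = e_\mu(Y,1).
\]

\begin{lem} \label{framelem}
We have
\begin{equation} \label{frameeqn}
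T_{\Lambda,\Omega}(\bd,\bs,k) = \frac{1}{\prod_\mu \Gamma_{s_\mu}} \sum_{\bu} \prod_{\nu \in \Lambda \cap \Omega} \frac{\theta(u_\nu)\,p^{-u_\nu(d_\nu+s_\nu)}}{\Gamma_{u_\nu}} \sum_{Y,U} \frac{\theta(\dim U)}{|\Aut(Y)|} \prod_{\mu \in \Omega} p^{s_\mu e_\mu(Y,U)},
\end{equation}
where $Y$ ranges over the pairs with $d_\lambda(Y) = d_\lambda$ for $\lambda \in \Lambda$ and $|N(Y)| = p^{k-|\bu|}$. For fixed $Y$, the sum over $U$ vanishes unless $Y \cong X/\prod Z_\mu$ for some tight frame on some $X$.
\end{lem}

\begin{proof}
Given a frame, choose a complement to $Z_\nu$ in $A_\nu^\perp$ and a complement to $A_\nu$ in $Z_\nu^\perp$. There are $p^{u_\nu(d_\nu+s_\nu)}$ choices. They give a decomposition $X = X_0 \times \prod F_\nu^{u_\nu}$ with a tight frame on $X_0$, and the construction is reversible. This accounts for the sum over $\bu$.

A tight frame amounts to a subgroup $Z = \prod Z_\mu$ with $Z_\mu \le S_\mu(X)$ that has the following property: with $Y = X/Z$, no non-identity element of $S_\mu(Y) \cap N(Y)$ lifts to $S_\mu(X)$, for any $\mu \in \Omega$. The other subspaces are then $A_\lambda = D_\lambda(Y)$. The extensions of $Y$ by $Z$ are classified by $\prod \Ext_\mu(Y)^{s_\mu}$. Each has $\prod p^{s_\mu d_\mu(Y)}$ automorphisms that are trivial on $Y$ and $Z$, and $|\Aut(Z)| = \prod \Gamma_{s_\mu}$. The sum over $U$ with coefficients $\theta(\dim U)$ selects the extensions with the stated property.
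\end{proof}

A central extension of $Y \times F_\lambda$ is given by its restrictions to the two factors and the commutator pairing between them, and these are arbitrary. The pairings form the space $D_{\mu/\lambda}(Y)$. Also $\dim \Ext_\mu(F_\lambda) = 2[\lambda=\mu]$; when $\lambda = \mu$, the two invariants are $x^p$ and $\sigma(x)x^{-\lambda}$ for a lift $x$ of a generator. Hence
\begin{equation} \label{product}
e_\mu(Y \times F_\lambda,U) = e_\mu(Y,U) + d_{\mu/\lambda}(Y/U) + [\lambda=\mu] \qquad \text{for } U \le Y.
\end{equation}
In particular, let $V$ be a product of pairs $F_\lambda$, and let a subscript denote an eigenspace. Then
\begin{equation} \label{abelian}
e_\mu(V) = \dim(\Lambda^2V)_\mu + \dim V_\mu.
\end{equation}

The next lemma adapts the fact that the center of a capable group has index bounded in terms of the derived subgroup (Isaacs~\cite{isa}).

\begin{lem} \label{corelem}
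Suppose that $\lambda\lambda' \in \Omega$ for all $\lambda,\lambda' \in \Lambda$. Let $Y = X/Z$ come from a tight frame, and let $|N(Y)| = p^k$. Then $Y = H \times \prod_{\lambda \in \Lambda} F_\lambda^{m_\lambda}$ with $\log_p|H| = O(k^3)$. The implied constant depends only on $|\Lambda|$.
\end{lem}

\begin{proof}
Since $\Phi(Y) \le N(Y)$, every conjugacy class of $Y$ has size at most $p^k$. Also $\Phi(Y)$ is generated by commutators and $p$-th powers of at most $2k$ elements. An element of $X$ that centralizes these elements modulo $Z$ centralizes $\Phi(X)$. So $C = C_X(\Phi(X))$ has index at most $p^{2k^2}$.

By the three subgroups lemma, $C' \le Z(X)$. Commutation therefore induces an equivariant bilinear map on the image $\bar C$ of $C$ in $Y/\Phi(Y)$, with central values of order dividing $p$. The eigenspaces $\bar C_\lambda$ with $\lambda \in \Lambda$ span a subspace of codimension $O(k^2)$ in $Y/\Phi(Y)$. Moreover
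\[
[\bar C_\lambda,\bar C_{\lambda'}] \le S_{\lambda\lambda'}(X) \cap X' \le Z.
\]
So $Y$ has an abelian subgroup of index $p^{O(k^2)}$, and hence $|Y:Z(Y)| = p^{O(k^3)}$.

Let $V = Y/N(Y)$. On the part of $Z(Y)$ lying over $V_\lambda$, the maps $y \mapsto y^p$ and $y \mapsto \sigma(y)y^{-\lambda}$ are homomorphisms into $N(Y)$. Thus $S_\lambda(Y)$ maps onto a subspace of codimension $O(k^3)$ in $V_\lambda$, and we can split off a factor of that dimension.
\end{proof}

\subsection{The Shape of the Count}

An \emph{$m$-marking} is a tuple $(\lambda_1,\dots,\lambda_m)$ in $\F_p^\times$ whose squares are distinct. Its \emph{pattern} is the set $\pi$ of all $(\{i,j\},l)$ with $i \ne j$ and $\lambda_i\lambda_j = \lambda_l^2$. Note that $l \notin \{i,j\}$. For a marking, take $\Lambda = \{\lambda_i\}$ and $\Omega = \{\lambda_i^2\}$. For $\bd,\bs \in \mathbb{N}^m$ and $k \ge -1$, define
\[
T_\pi(\bd,\bs,k) = \sum T_{\Lambda,\Omega}(\bd',\bs,k+[1 \in \Lambda]), \qquad d_i' = d_i - [\lambda_i = 1],
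\]
where the sum is over the markings with pattern $\pi$. The pairs being counted have order $p^{|\bd|+|\bs|+k}$. The shift reflects the fact that the $p$-th power map behaves like an extra generator of weight $1$. Let $T_m = \sum_\pi T_\pi$. By Equation~\ref{cauchy}, $T_0(n) = f(p^n)$.

\begin{thm} \label{formthm}
Fix $m$. There is a polynomial $h = h(k)$, independent of $p$, such that for all $\pi$, $k$, $\bd$ and $\bs$,
\[
T_\pi(\bd,\bs,k) = \frac{p^{C_\pi(\bd,\bs)}}{\prod_i \Gamma_{d_i}\Gamma_{s_i}} \sum_Q c_Q\, p^{Q(\bd,\bs)}, \qquad C_\pi = \sum_l s_l\binom{d_l}{2} + \sum_{(\{i,j\},l) \in \pi} d_id_js_l.
\]
Here $Q$ ranges over the integer combinations of $d_i$, $s_i$, $d_id_j$ and $d_is_j$ $(i \ne j)$ whose coefficients are at most $h$ in absolute value. The numbers $c_Q$ are independent of $\bd$ and $\bs$ and have height at most $h$.
\end{thm}

\begin{proof}
Fix a marking, and ignore the shift for the moment. By Lemma~\ref{forget}, we may add all products $\lambda_i\lambda_j$ to $\Omega$ and sum over the new dimensions $s_\mu$. These are at most $k$, and $k$ decreases by their sum.

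Apply Lemmas~\ref{framelem} and~\ref{corelem}. Write $Y = H \times \prod F_\lambda^{m_\lambda}$, where $H$ has no direct factor $F_\lambda$ with $\lambda \in \Lambda$. Put $a_\lambda = d_\lambda(H) = d_\lambda - m_\lambda$ and $z_\lambda = \dim S_\lambda(H)$. A decomposition of this kind amounts to a choice of complements to $D_\lambda^\circ(Y)$ and $S_\lambda^\circ(Y)$, so there are $\prod p^{m_\lambda(a_\lambda+z_\lambda)}$ of them. We may therefore sum over $H$ instead of $Y$, replacing $1/|\Aut(Y)|$ by
\[
\frac{1}{|\Aut(H)|} \prod_\lambda \frac{p^{-m_\lambda(a_\lambda+z_\lambda)}}{\Gamma_{m_\lambda}} = \frac{1}{|\Aut(H)|} \prod_\lambda \frac{p^{-(d_\lambda-a_\lambda)z_\lambda}}{\Gamma_{d_\lambda}} \prod_{i=0}^{a_\lambda-1} (p^{d_\lambda}-p^i).
\]
The right side vanishes if some $d_\lambda < a_\lambda$. So $H$ may range over a finite set that does not depend on $\bd$ or $\bs$.

Each $U$ lies in $N(Y) = N(H)$. Let $V = Y/N(Y)$. By Equation~\ref{product},
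\[
e_\mu(Y,U) = \dim(\Lambda^2V)_\mu + \dim V_\mu + \sum_{\lambda \in \Lambda,\ \mu/\lambda \notin \Lambda} d_\lambda\, d_{\mu/\lambda}(H/U) + \text{const},
\]
where the constant depends only on $H$, $U$ and $\mu$. Multiply by $s_\mu$ and sum over $\mu$. For $\mu = \lambda_l^2$, the first term gives $C_\pi$. For the added weights it gives multiples of $d_id_j$ with $i \ne j$. A term $d_ls_l$ can come only from $\dim V_\mu$, and it occurs exactly when $\lambda_l = 1$. In that case the shift absorbs it, because
\[
\binom{d_l-1}{2} + (d_l-1) = \binom{d_l}{2} \qquad \text{and} \qquad \frac{1}{\Gamma_{d_l-1}} = \frac{p^{d_l-1}(p^{d_l}-1)}{\Gamma_{d_l}}.
\]
The second expression vanishes at $d_l = 0$, as it should. The shift creates only permitted terms elsewhere.

Finally, suppose $|H| \le p^a$. Then $|\Aut(H)|$ divides $p^{a^2}\Gamma_a$, the constants above are $O(a^2)$, and there are $p^{O(a^3)}$ choices of $H$ and $U$. There are at most $p^m$ markings. This gives the polynomial bounds.
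\end{proof}

\section{Recovering the Refined Counts}
\label{s_recover}

Call a family of numbers, depending on $p$ and on integer parameters, \emph{accessible} if a short program computes it from $f(p^n)$ whenever $n$ exceeds some fixed polynomial in the parameters. The goal of this section is to prove that each $T_\pi$ is accessible.

\begin{lem} \label{expansion}
Fix $m$. Let $t \ge 1$, $K = C_0t$ and $n = |\bd|+|\bs|+\ell$. If $\ell$ exceeds a suitable constant multiple of $t+|\bd|+|\bs|$, then
\[
\Bigl| T_m(\bd,\bs,\ell) - \sum_{k=-1}^{K} \ \sum_{d+s=\ell-k} T_{m+1}((\bd,d),(\bs,s),k) \Bigr| \le p^{2n^3/27-(t-5)n^2}.
\]
\end{lem}

\begin{proof}
We compare the contributions of each pair $X$ of order $p^n$ to the two sides. On either side, the masses of all frames for all markings have total absolute value at most $p^{4n^2}$. So by Theorem~\ref{typicalthm}, the pairs that are not $K$-typical fall within the error term.

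Let $X$ be $K$-typical with scalar $\lambda$, and fix an $m$-marking. If $\lambda^2 = \lambda_i^2$ for some $i$, then any frame has $\dim Z_{\lambda^2} \ge n/5 > s_i$, so both contributions vanish. Otherwise, consider a new mark $\lambda'$. If $\lambda' = \lambda$, then every frame has $d+s \ge n-K \ge \ell-K$. All of these frames occur in the double sum, and by Lemma~\ref{forget} their total mass equals the mass counted in $T_m$.

Suppose $\lambda' \ne \lambda$. Every homomorphism to a pair $F_\nu$ kills $S_{\lambda^2}^\circ$, so $d_{\lambda'}(X) \le K$. Every element of $D_\lambda^\circ$ kills $S_{\lambda'^2}$, so $\dim S_{\lambda'^2} \le 4n/5$. Thus $d+s \le K+1+4n/5 < \ell-K$, and no such frame occurs in the double sum.
\end{proof}

\begin{thm} \label{stepthm}
Fix $m$. If $\ell$ exceeds a suitable polynomial in $|\bd|+|\bs|+k$, then a short program computes $T_{m+1}((\bd,d),(\bs,s),k)$, for any given $d$ and $s$, from any rational number within $p^{2\ell^3/27-(k+5)\ell^2}$ of $T_m(\bd,\bs,\ell)$.
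\end{thm}

\begin{proof}
Apply Lemma~\ref{expansion} with $t = |\bd|+|\bs|+k+10$. Its error is then at most $p^{2\ell^3/27-(k+5)\ell^2}$. Since $\bd$ and $\bs$ are fixed, Theorem~\ref{formthm} gives Laurent polynomials $P_{-1},\dots,P_K$ with
\[
T_{m+1}((\bd,d),(\bs,s),j) = \frac{p^{s\binom d2}}{\Gamma_d\Gamma_s}\, P_j(p^d,p^s) \qquad \text{for all } d,s \ge 0.
\]
Their exponents and heights are at most some $h$ that is polynomial in $t$. In the notation of Lemma~\ref{decode}, we thus know $\sum_j \Sigma(P_j,\ell-j)$ to within twice this error. Multiply through by $\Gamma_h^h$ to clear denominators.

Let $j \le k$, and suppose that $P_{-1},\dots,P_{j-1}$ have been found and their terms subtracted. For $j < j' \le K$ we have $\psi(\ell-j') \le \psi(\ell-j) - \ell^2/5$. By Lemma~\ref{decode}(a), the later terms and the error together are therefore at most $p^{\psi(\ell-j)-\ell^2/6}$. Lemma~\ref{decode}(b) now recovers $P_j$.
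\end{proof}

\begin{cor} \label{accessible}
For each fixed $m$ and each pattern $\pi$, the numbers $T_\pi(\bd,\bs,k)$ are accessible.
\end{cor}

\begin{proof}
Theorem~\ref{stepthm} with $m = 0$ and $\ell = n$ shows that $T_1$ is accessible. Induction on $m$ shows the same for $T_m$. Distinct patterns have distinct cubic parts $C_\pi$. So Lemma~\ref{digits}(b), applied to $T_m \cdot \prod \Gamma_{d_i}\Gamma_{s_i}$, recovers every coefficient in Theorem~\ref{formthm} for every $\pi$.
\end{proof}

\section{Counting Subspaces and Representations}
\label{s_reps}

\subsection{Arrangements of Subspaces}

\begin{thm} \label{subspacethm}
Fix $I \ge 10$, and let $p > 10^{I+2}$. Let $d$, $k_i$ and $b_{ij}$ be integers with $1 \le k_i \le d$ and $k_1 = \cdots = k_{10} = 1$. The number of tuples $(L_1,\dots,L_I)$ of subspaces of $\F_p^d$ with $\dim L_i = k_i$ and $\dim(L_i \cap L_j) = b_{ij}$ for $i < j$ is accessible.
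\end{thm}

We need two more facts about extensions.

\begin{lem} \label{extlem}
\emph{(a)} With $N = N(Y)$, we have $e_\mu(Y,U) \ge e_\mu(Y/N) - d_\mu(N/[N,Y])$.

\emph{(b)} Suppose that all composition factors of the pair $Y$ have order $p$ and that $\Ext_\mu(Y) \ne 0$. Then $\mu$ is the weight of one composition factor, or the product of the weights of two different factors in a composition series.
\end{lem}

\begin{proof}
(a) This follows from the inflation--restriction sequence
\[
0 \to D_\mu(Y/N) \to D_\mu(Y) \to D_\mu(N/[N,Y]) \to \Ext_\mu(Y/N) \to \Ext_\mu(Y),
\]
because inflated extensions lie in $\Ext_\mu(Y,U)$.

(b) Choose a central $F_\alpha \le Y$. If $\alpha \ne \mu$, then its preimage in an extension is $F_\mu \times F_\alpha$. Commutation with this copy of $F_\alpha$ defines an element of $D_{\mu/\alpha}(Y/F_\alpha)$. If that element is zero, the extension is inflated from $Y/F_\alpha$. Now use induction.
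\end{proof}

\begin{proof}[Proof of Theorem~\ref{subspacethm}]
\emph{Step 1: Choosing the weights.} Let $m = 10^{I+1}+1$, and index the marks by $0,\dots,m-1$. Take the pattern $\pi$ in which $\lambda_i\lambda_j = \lambda_l^2$ exactly when $i+j = 2l$. Its markings are $\lambda_a = c\zeta^a$, where $c \in \F_p^\times$ is arbitrary and $\zeta$ has order greater than $2m-2$. Let $\tau(p) > 0$ be the number of such $\zeta$. A fixed program computes $\tau(p)$, since $[e \mid p-1] = \lfloor (p-1)/e \rfloor - \lfloor (p-2)/e \rfloor$. All exponents of $\zeta$ below are small enough to be compared as integers.

Put $a_i = 10^i$ for $1 \le i \le I$, and define
\[
\alpha_0 = c, \qquad \alpha_i = c\zeta^{a_i}, \qquad \omega_i = c^2\zeta^{a_i}, \qquad \mu_{ij} = c^2\zeta^{a_i+a_j+2} \quad (i \le j).
\]
The $\alpha_i$ are marks, and the $\omega_i$ and $\mu_{ij}$ are squares of distinct marks. Let $\Lambda = \{\alpha_i\}$ and $\Omega = \{\omega_i,\mu_{ij}\}$. Sum $T_\pi$ over all the other dimensions, keeping the order of the pairs fixed. By Lemma~\ref{forget} and Corollary~\ref{accessible}, the numbers
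\[
T(\bs) = \sum_{c,\zeta} T_{\Lambda,\Omega}(\bd',\bs,k+[1 \in \Lambda])
\]
are accessible. Here we take $k = \sum k_i$, $d_0' = d-[\alpha_0=1]$, and $d_i' = 1-[\alpha_i=1]$ for $i \ge 1$.

By Equation~\ref{frameeqn}, $T(\bs)\prod\Gamma_{s_\mu}$ is a Laurent polynomial in the variables $p^{s_\mu}$, with polynomially bounded exponents and heights. By Lemma~\ref{digits}(b), its coefficients are accessible. Put $b_{ii} = k_i$. We evaluate the coefficient made up of the terms $(c,\zeta,\bu,Y,U)$ with
\begin{equation} \label{monomial}
e_{\omega_i}(Y,U) - u_{\omega_i} = d-k_i, \qquad e_{\mu_{ij}}(Y,U) - u_{\mu_{ij}} = b_{ij} \qquad \text{for all } i \le j.
\end{equation}

\emph{Step 2: Only $c = \zeta^2$ occurs.} Let $N = N(Y)$ and $V = Y/N$. Since $\omega_i = \alpha_0\alpha_i$, Equation~\ref{abelian} gives $e_{\omega_i}(V) \ge d$. If $\alpha_0$ or $\alpha_i$ equals $1$, the term $\dim V_{\omega_i}$ makes up for the shift. By Lemma~\ref{extlem}(a),
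\begin{equation} \label{middle}
d_{\omega_i}(N/[N,Y]) + u_{\omega_i} \ge k_i.
\end{equation}
But $\log_p|N| + |\bu| = k + [1 \in \Lambda]$. So the composition factors of $N$ are copies of the $F_{\omega_i}$, apart from at most one further factor $F_\nu$. If $1 \notin \Lambda$, there is no further factor, and $F_{\omega_i}$ occurs at most $k_i$ times.

For $i \le 10$, Equation~\ref{monomial} shows that $\Ext_{\mu_{ii}}(Y) \ne 0$. By Lemma~\ref{extlem}(b), $\mu_{ii} = \gamma_i\zeta^{x_i}$. Here $\gamma_i$ is one of the nine products of one or two of the symbols $c$, $c^2$, $\nu$, and $x_i$ is a sum of at most two of the $a_l$. Two indices $i \ne j$ must have the same symbol $\gamma_i = \gamma_j$, and then $2a_i + x_j = 2a_j + x_i$. Comparing decimal digits gives $x_i = 2a_i$. So the expression for $\mu_{ii}$ is $\alpha_i^2$, $\alpha_i\omega_i$ or $\omega_i^2$.

The first gives $\zeta^2 = 1$, which is false. The third gives $c^2 = \zeta^2$. Then no $\alpha_l$ has square $1$, so $1 \notin \Lambda$. But this case requires two factors $F_{\omega_i}$ in $N$, whereas $k_i = 1$. Hence the second holds, and $c = \zeta^2$.

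\emph{Step 3: The coefficient.} Now
\[
\alpha_0 = \zeta^2, \qquad \alpha_i = \zeta^{2+a_i}, \qquad \omega_i = \zeta^{4+a_i}, \qquad \mu_{ij} = \zeta^{6+a_i+a_j}.
\]
So $1 \notin \Lambda$ and $\Lambda \cap \Omega = \emptyset$, which gives $\bu = 0$. By Equation~\ref{middle}, $N$ is central in $Y$ and equals $\prod W_i$, with $W_i \cong F_{\omega_i}^{k_i}$. Thus $Y$ and its central extensions have class at most $3$, and we may pass to Lie rings by the Lazard correspondence~\cite[Chapter 10]{khu}.

Decomposing by weights gives
\[
Y = V_0 \oplus \langle v_1,\dots,v_I \rangle \oplus W_1 \oplus \cdots \oplus W_I,
\]
where $V_0 \cong F_{\alpha_0}^d$ and $v_i$ has weight $\alpha_i$. The only possible brackets are the linear maps $\beta_i : V_0 \to W_i$ given by $\beta_i(x) = [x,v_i]$, and these are arbitrary. So the sum over $Y$ with weights $1/|\Aut(Y)|$ is the sum over all tuples $(\beta_i)$, divided by $\Gamma_d(p-1)^I\prod\Gamma_{k_i}$.

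The weight $\mu_{ij}$ does not occur in $Y$. An extension by $F_{\mu_{ij}}$ is therefore given by the linear forms $\phi_i = [v_j,\cdot\,]$ on $W_i$ and $\phi_j = [v_i,\cdot\,]$ on $W_j$. The only Jacobi identity of this weight is the one for $(x,v_i,v_j)$, and it reads $\phi_i\beta_i = \phi_j\beta_j$. For $i = j$ there is a single form and no condition, so $e_{\mu_{ii}}(Y,U) = k_i - \dim U_{\omega_i}$. Equation~\ref{monomial} thus forces $U = 1$.

Suppose $\beta_i$ is onto. In an extension by $F_{\omega_i}$, the part of weight $\omega_i$ is spanned by brackets $[x,v_i]$ and $F_{\omega_i}$, so it is killed by $p$ and by $\sigma-\omega_i$. The extension classes then form the space $V_0^*/\beta_i^*(W_i^*)$, and $e_{\omega_i}(Y) = d-k_i$. If instead $\beta_i$ has corank $r > 0$, then $F_{\omega_i}^r$ is a direct factor of $Y$, and Equation~\ref{product} gives $e_{\omega_i}(Y) = d-k_i+2r$. So Equation~\ref{monomial} forces every $\beta_i$ to be onto.

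Put $L_i = \beta_i^*(W_i^*) \le V_0^*$. Then $\dim L_i = k_i$ and $e_{\mu_{ij}}(Y) = \dim(L_i \cap L_j)$. Each $L_i$ comes from $\Gamma_{k_i}$ maps $\beta_i$. So our coefficient is $\tau(p)/(\Gamma_d(p-1)^I)$ times the number of arrangements in the statement.
\end{proof}

\subsection{A Proof of Theorem~\ref{repthm}}

We use von Staudt's constructions with matrix entries. By summing Theorem~\ref{subspacethm} over the $b_{ij}$, we may impose conditions on some pairwise intersections and leave the others free. In particular we can require containments and trivial intersections. The ten lines are left free, and we divide by the number of ways to choose them. If two subspaces meet trivially, their sum is the only subspace of the right dimension that contains both. If two subspaces span the whole space, their intersection is characterized in the same way. So we may introduce such sums and intersections as new subspaces.

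Take $d = 3r$. Start with four $r$-dimensional subspaces, any three of which span. There are $\Gamma_{3r}/\Gamma_r$ such quadruples, and they are all equivalent under $\GL(3r,\F_p)$. For $a,b \in M_r(\F_p)$, put $P(a,b) = \{(ax,bx,x) : x \in \F_p^r\}$. We may take the four subspaces to be
\[
E_1 = \{(x,0,0)\}, \qquad E_2 = \{(0,x,0)\}, \qquad O = P(0,0), \qquad P(1,1).
\]
Let $L = O + P(1,1)$ and $E_3 = L \cap (E_1+E_2)$. The $r$-dimensional subspaces of $L$ that meet $E_1+E_2$ trivially are exactly the $P(a,a)$, and $\dim(P(a,a) \cap O) = r - \operatorname{rank} a$. Introduce one such subspace for each generator of $R$. We have
\begin{align*}
P(a,b) &= (P(a,a)+E_2) \cap (P(b,b)+E_1), \\
P(b,ab) &= (O+P(1,a)) \cap (P(b,b)+E_2), \\
P(b,a+b) &= (E_3+P(0,a)) \cap (P(b,b)+E_2), \\
P(b,b) &= (P(a,b)+E_1) \cap L.
\end{align*}
For all $a$ and $b$, each sum here is direct, and each pair of subspaces being intersected spans the whole space.

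Write each relation of $R$ as an equality of two polynomials with non-negative coefficients. Construct both sides, and require the resulting subspaces to coincide. The number of subspaces used depends only on $R$. The number of arrangements is $\Gamma_{3r}/\Gamma_r$ times the number of homomorphisms with the prescribed ranks. \qed

\section{Counting Computations}
\label{s_machines}

\subsection{A Ring Whose Modules are Arrays}

Computations are customarily encoded as arrays that satisfy local constraints; see Beame, Van den Broeck, Gribkoff and Suciu~\cite{bvgs} for this in the setting of $\sP_1$. To encode arrays in a ring, we need infinitely many conjugates of certain elements to commute. As in Baumslag's group~\cite{bau}, an extra direction lets finitely many relations enforce this.

Let $\mathcal{S}$ be a finite alphabet. Let $R_0$ be the ring with generators $y_i^{\pm1}$ and $e_i$ for $i = 1,2,3$, together with $\Delta_1$, $\Delta_2$, $S$, and $T_\xi$ for $\xi \in \mathcal{S}$. The relations are as follows.
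\begin{enumerate}
\item The $y_i$ commute. Each $e_i$ is idempotent and commutes with $y_j$ and $e_j$ for $j \ne i$.
\item For $\{i,j\} = \{1,2\}$, the element $\Delta_i$ commutes with $y_iy_3$, $y_j$, $e_1$, $e_2$ and $e_3$. Also $\Delta_ie_i = \Delta_ie_3 = e_ie_3$.
\item The $T_\xi$ are orthogonal idempotents with sum $1$. They and $S$ commute with $y_3$, $e_3$, $\Delta_1$ and $\Delta_2$.
\end{enumerate}
Put $e = e_1e_2e_3$. An \emph{array module} over $\F_p$ is a direct sum of lines indexed by $(i,j,l) \in (\Z/L\Z)^3$, for some $L \ge 1$, with the following action. The $y$'s shift the three coordinates. The elements $e_1$, $e_2$, $e_3$, $\Delta_1$, $\Delta_2$ act as $[i=0]$, $[j=0]$, $[l=0]$, $[i=l]$, $[j=l]$. The element $T_\xi$ acts as $[\xi(i,j) = \xi]$ for an array $\xi(i,j)$ of symbols, and $S$ acts as a function $S(i,j) \in \F_p$. An array module is determined up to isomorphism by these two arrays and the three scalars $y_i^L \in \F_p^\times$, and every choice occurs. It is simple, with automorphism group $\F_p^\times$.

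\begin{lem} \label{arraylem}
Let $M$ be a finite-dimensional $R_0$-module over $\F_p$ on which $e$ has rank $1$. Then $M = M_1 \oplus M_0$, where $M_1$ is an array module and $eM_0 = 0$.
\end{lem}

\begin{proof}
Write $e_a^{(i)} = y_a^ie_ay_a^{-i}$, and let $e_{ijl} = e_1^{(i)}e_2^{(j)}e_3^{(l)}$. This is a conjugate of $e$, so it is an idempotent of rank $1$. We claim that every generator other than the $y$'s commutes with every $e_{ijl}$.

Conjugating relation 2 by $(y_1y_3)^i$ gives $\Delta_1e_3^{(i)} = \Delta_1e_1^{(i)} = e_1^{(i)}e_3^{(i)}$. Let $T$ be one of $T_\xi$, $S$, $e_1$, $e_2$. It commutes with $y_3$, $e_3$ and $\Delta_1$, and hence with $e_1^{(i)}e_3^{(i)}$. Conjugating by powers of $y_3$ shows that it commutes with all $e_1^{(i)}e_3^{(l)}$. Likewise it commutes with all $e_2^{(j)}e_3^{(l)}$, and so with $e_{ijl}$. The same argument with $y_1$ in place of $y_3$ shows that $e_3$ commutes with all $e_1^{(i)}e_3^{(l)}$, and it commutes with $e_2^{(j)}$ by relation 1. For $\Delta_1$ and $\Delta_2$ the claim follows directly from relation 2.

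So the $e_{ijl}$ commute with one another, and any two of them are equal or orthogonal on $M$. The sum of the distinct ones commutes with $R_0$. This gives $M = M_1 \oplus M_0$, where $M_1$ is the direct sum of the distinct lines $e_{ijl}M$. The $y$'s permute these lines, and the other generators preserve them.

We have $e_{ijl} = e$ on $M$ exactly when each of $e_1^{(i)}$, $e_2^{(j)}$ and $e_3^{(l)}$ fixes $eM$. The stabilizer of $eM$ in $\Z^3$ is therefore a product $L_1\Z \times L_2\Z \times L_3\Z$, and the $e_a$ act as in an array module. By relation 2, $\Delta_1$ acts on $e_{ijl}M$ both as $[L_1 \mid i-l]$ and as $[L_3 \mid i-l]$. So $L_1 = L_3$, and similarly $L_2 = L_3$. Finally, $T_\xi$ and $S$ commute with $y_3$, so their values do not depend on $l$.
\end{proof}

\begin{thm} \label{machinethm}
Let $g$ be a function in $\sP$ on binary words. For all sufficiently large $p$, the sum of $g(w)$ over the words $w$ of length $\rho$ that represent multiples of $p$ is accessible, with parameter $\rho$.
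\end{thm}

\begin{proof}
Take a one-tape polynomial-time machine with $g(w)$ accepting paths. Encode its computations as $L \times L$ arrays in the usual way. Column $0$ is an end marker. Row $0$ holds the input digits in cells $1,\dots,\rho$, least significant first, followed by blanks. Each row records the transition that produces the next, a halted configuration is repeated, and row $L-1$ accepts.

These conditions amount to forbidding finitely many local patterns, which may refer to the marked row and column. Each forbidden pattern gives one relation, saying that a product of conjugates of the $T_\xi$, $e_i$ and $1-e_i$ is zero. Let $B$ be the sum of the $T_\xi$ over the symbols that carry the input digit $1$. Add the relations
\[
S = (1-e_1)(B + 2y_1^{-1}Sy_1), \qquad e_1e_2\,y_1^{-1}Sy_1 = 0.
\]
In an array module, the first determines $S$ uniquely and gives $S(1,0) = \sum_{i \ge 1} 2^{i-1}B(i,0)$. The second then says that the input is divisible by $p$. Let $R$ be the resulting quotient of $R_0$. Let $T_*$ be the sum of the $T_\xi$ over the symbols that carry an input digit. Then $e_2e_3T_*$ has rank $\rho$ on an array module. Include $e$ and $e_2e_3T_*$ among the generators of $R$.

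For $a = 0,1$, let $\mathcal{Z}_a$ be the power series in which the coefficient of $x^rz^\rho$ is $1/\Gamma_r$ times the number of homomorphisms $R \to M_r(\F_p)$ with $\operatorname{rank} e = a$ and $\operatorname{rank} e_2e_3T_* = \rho$. These coefficients are accessible by Theorem~\ref{repthm}. Equivalently, $\mathcal{Z}_a$ counts modules $M$ with weights $1/|\Aut(M)|$. There are no non-zero homomorphisms between the two summands in Lemma~\ref{arraylem}, so
\[
\mathcal{Z}_1/\mathcal{Z}_0 = (p-1)^2 \sum_{L,\rho} n_{L,\rho}\, x^{L^3}z^\rho,
\]
where $n_{L,\rho}$ is the number of permitted arrays. Dividing the power series shows that $n_{L,\rho}$ is accessible. Once $L$ exceeds the running time of the machine, which is polynomial in $\rho$, this is the required sum.
\end{proof}

\subsection{A Proof of Theorem~\ref{mainthm}}

Apply Theorem~\ref{machinethm} to the following universal machine, and let $p_0$ be the resulting bound on $p$. Given a word of length $\rho$ that represents the integer $q$, the machine rejects unless $q$ is prime~\cite{aks}. It then decodes $\rho$ as a triple $(\alpha,m,\beta)$. For this it uses a fixed polynomial bijection $\mathbb{N}^3 \to \mathbb{N}$ with $\rho \ge \max(\alpha,m,\beta)$. Finally it simulates machine number $\alpha$ on the input $(q,1^m)$ for $\beta$ steps. This takes time polynomial in $\rho$.

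Given $g$, let $\alpha$ be the number of a machine for $g$, and let $\beta$ be a polynomial in $m+\log p$ that exceeds both its running time and $\log_2 p$. The only prime multiple of $p$ is $p$ itself. So the sum in Theorem~\ref{machinethm} equals $g(p,1^m)$. This proves the first statement, and part (a) is the case in which $g$ ignores its first argument.

For part (b), we store the instance in the prime. Let $p(a)$ be the least prime greater than $a^3$. By Ingham's theorem~\cite{ing}, $p(a) < (a+1)^3$ for all large $a$, so $p(a)$ determines $a$. Fix such an $a_0$ with $a_0^3 > p_0$, and build $p(a_0)$ into the algorithm.

For $b \in \{0,1\}$, each binary digit of $p(2a+b)$ can be computed from $p(a)$ in $\mathrm{P}^{\mathrm{NP}}$. By Toda's theorem~\cite{tod} in its one-query form, it can be computed from a single value of a $\sP$ function of $p(a)$, $b$ and the position of the digit. By the first statement, an oracle for $f$ therefore lets us pass from $p(a)$ to $p(2a+b)$ in polynomial time. Given a binary word $w$, we append its digits to $a_0$ one at a time and obtain a prime that encodes $w$. Any $\sP$ function of $w$ is a $\sP$ function of this prime, so one more query computes it. Every query $p^n$ has polynomially many binary digits. \qed

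\appendix
\section{Numerical Estimates for Theorem~\ref{mainthm}}
\label{a_estimates}

The first lemma is used in Section~\ref{s_typical}. The other two recover coefficients from digits.

\begin{lem} \label{cubic}
For each $\delta > 0$ there is an $\eta > 0$ with the following property. If $d+m \le n$ and $0 \le u \le \min(d,m+1)$, then $(m-u)(d^2+um)/2 \le (2/27-\eta)n^3$ unless $u$, $|d-2n/3|$ and $|m-n/3|$ are all at most $\delta n$.
\end{lem}

\begin{proof}
We may assume $u \le m$. If $m \le d$, then
\[
(m-u)(d^2+um) = md^2 - u(d^2-m^2) - u^2m \le md^2 - u^3,
\]
and $md^2$ attains its maximum $4n^3/27$ only at $d = 2n/3$, $m = n/3$. If $m > d$, put $N = d+m$. The numbers $m-u$ and $2(d^2+um)/N$ have sum at most $N$, because $u \le d$. Their product is thus at most $N^2/4$, and $(m-u)(d^2+um)/2 \le n^3/16$.
\end{proof}

\begin{lem} \label{digits}
\emph{(a)} Let $e_1 > e_2 > \cdots > e_v$ be known integers with gaps at least $h+2$. Let $c_i$ be integers with $|c_i| \le p^h$. A short program computes the $c_i$ from any rational number within $p^{e_v-1}$ of $\sum c_ip^{e_i}$.

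\emph{(b)} Fix $v$. Let $F(\mathbf{x}) = \sum_Q c_Qp^{Q(\mathbf{x})}$, where $Q$ ranges over the integer-valued polynomials in $v$ variables of degree at most $3$, with constant term $0$ and coefficients in $\frac12\Z \cap [-h,h]$. If the $c_Q$ have height at most $h$, then a short program computes them from one value $F(\mathbf{x})$, with $\mathbf{x}$ polynomially bounded in $h$.
\end{lem}

\begin{proof}
(a) Divide by $p^{e_1}$ and round to the nearest integer to get $c_1$. Subtract $c_1p^{e_1}$ and repeat.

(b) Take $x_i = L^{4^i}$. Distinct monomials become distinct powers of $L$. If $L$ is a large multiple of $h^3$, the values $Q(\mathbf{x})$ are therefore at least $L/4$ apart. Multiply by $\Gamma_h^h$ and apply (a).
\end{proof}

\begin{lem} \label{decode}
Let $P(x,y) = \sum_{|a|,|b| \le h} c_{ab}x^ay^b$, where $h \ge 1$ and the $c_{ab}$ are integers with $|c_{ab}| \le p^h$. Put
\[
\Sigma(P,N) = \sum_{d+s=N} \frac{p^{s\binom d2}}{\Gamma_d\Gamma_s}\,P(p^d,p^s), \qquad \psi(N) = \frac{2N^3}{27} - \frac{2N^2}{3}.
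\]
There is an absolute constant $C$ such that the following hold for $N \ge Ch^3$.

\emph{(a)} $|\Sigma(P,N)| \le p^{\psi(N)+O(hN)}$.

\emph{(b)} A short program computes all $c_{ab}$ from any rational number within $p^{\psi(N)-N^2/10}$ of $\Sigma(P,N)$.
\end{lem}

\begin{proof}
Write $N = 3M+r$ with $r \in \{0,1,2\}$, and put $d = 2M+j$ and $s = M+r-j$. The exponent $s\binom d2 - d^2 - s^2$ equals its value at $j = 0$ plus $-Mq(j) + c(j)$, where
\[
q(j) = \tfrac32 j(j+1) - 2rj, \qquad c(j) = \tfrac12(j^2-j)(r-j) - j^2 - (r-j)^2 + r^2 = -\tfrac12 j^3 + O(j^2).
\]
Let $\kappa = p^{(M+r)\binom{2M}2}/(\Gamma_{2M}\Gamma_{M+r})$, so that $\kappa = p^{\psi(N)+O(N)}$. Then
\[
\Sigma(P,N) = \kappa \sum_{j=-2M}^{M+r} \Theta_j(p^M), \qquad \Theta_j(x) = x^{-q(j)}\,p^{c(j)}\,R_j(x)\,P(x^2p^j,\,xp^{r-j}),
\]
where, for $j \ge 0$,
\[
R_j(x) = \frac{\prod_{i=0}^{j-1}(1-p^{i-r}x^{-1})}{\prod_{i=1}^{j}(1-p^{-i}x^{-2})}, \qquad R_{-j}(x) = \frac{\prod_{i=0}^{j-1}(1-p^{i}x^{-2})}{\prod_{i=1}^{j}(1-p^{-r-i}x^{-1})}.
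\]
Each $R_j$ is a power series in $x^{-1}$ with constant term $1$. The absolute values of its coefficients have sum at most $p^{j^2/2+1}$.

In the range of summation, $|R_j(p^M)| \le 2$ and $c(j) \le Mj^2 + O(j^2)$. Hence
\begin{equation} \label{tail}
|\Theta_j(p^M)| \le p^{-Mj^2/3 + O(hM)}.
\end{equation}
This proves (a).

For (b), form the Laurent series $\sum_{j \in \Z} \Theta_j(x) = \sum_w A_wx^{-w}$. The $A_w$ are explicit linear functions of the $c_{ab}$, and they do not depend on $M$. Let $J$ be a large constant multiple of $h$, and let $w_1 = q(-J)+3h$. For $w \le w_1$, only terms with $|j| \le 4J$ contribute to $A_w$. So $A_w \in p^{-O(h^3)}\Z$ and $|A_w| \le p^{O(h^3)}$. Truncating these terms after $x^{-w_1}$, and using Equation~\ref{tail} for the others, gives
\[
\Bigl| \Sigma(P,N)/\kappa - \sum_{w \le w_1} A_wp^{-Mw} \Bigr| \le p^{-M(w_1+1)+O(h^3)}.
\]
The permitted error in the input is smaller than this. Since $M$ exceeds a large multiple of $h^3$, Lemma~\ref{digits}(a) recovers $A_w$ for all $w \le w_1$.

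We now find the $c_{ab}$ by downward induction on $e = 2a+b$. After subtracting the contributions of the known coefficients, we may assume that $c_{ab} = 0$ whenever $2a+b > e$. Take $w = q(-J)-e$. The contribution of $j = -J$ to $A_w$ is exactly
\[
p^{c(-J)} \sum_{2a+b=e} c_{ab}\,p^{e(r+J) - a(3J+2r)}.
\]
Any other $j$ that contributes has $q(j) \le q(-J)$, so $-J < j \le J+2$. Its contribution is at most $p^{c(j)+j^2/2+O(hJ)}$. This bound is largest at $j = -J+1$, where $c(j) = c(-J) - 3J^2/2 + O(J)$. So $A_wp^{-c(-J)}$ approximates the displayed sum to within $p^{-J^2+O(hJ)}$. The exponents in that sum are $O(hJ)$ and are at least $3J$ apart. Since $J$ is a large multiple of $h$, Lemma~\ref{digits}(a) recovers the $c_{ab}$ with $2a+b = e$.
\end{proof}

\end{document}
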